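# Generic generators in $\mathcal Z$-stable C\*-algebras and in simple C\*-algebras with strict comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero $\mathcal Z$-stable C\*-algebra has generator rank one, as conjectured by Thiel. Consequently every $\mathcal Z$-stable C\*-algebra has real rank at most one, and a generic element of a separable one is a generator. We also prove generator rank one for all simple, separable, unital, infinite-dimensional tracial C\*-algebras with strict comparison. These include the reduced C\*-algebras of nonabelian free groups.

## 1. Introduction

For a unital separable C\*-algebra $A$, the *generator rank* $\operatorname{gr}(A)$ is the least $n$ such that the self-adjoint $(n+1)$-tuples generating $A$ are dense in $A_{\rm sa}^{n+1}$. Thiel [T1] defined this invariant for all C\*-algebras and showed that it dominates the real rank. If $A$ is separable and $\operatorname{gr}(A)\le1$, then the elements $g$ with $C^*(g)=A$ form a dense $G_\delta$-set.

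### Previous results

Thiel and Winter [TW] proved that unital separable $\mathcal Z$-stable algebras have a generator. Elliott, Li and Niu [ELN2] proved the same for simple separable unital tracial algebras with strict comparison, adapting the solution of the generator problem for II$_1$ factors [O]; see also [BCC, M]. Some regularity is needed: simple AH-algebras can have arbitrarily large real rank [V] and can fail to be singly generated [ELN1].

*Density* of generators was known for:

- AF-algebras [T1] and $\mathcal Z$-stable approximately subhomogeneous algebras [T2];
- $\mathcal Z$-stable algebras of real rank zero [T3];
- simple tracially AF algebras [BCC];
- unital pure algebras of real rank zero and stable rank one whose quasitraces are traces [ELN2, Theorem 1.5].

Each of these results relies on real rank zero or on subhomogeneous approximation. Thiel conjectured that $\mathcal Z$-stability alone suffices, and noted that even the resulting bound on the real rank was unknown [T2, Remark 5.11]. The simple unital case is [T3, Question 5.9].

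### New results

**Theorem A.** *Every nonzero $\mathcal Z$-stable C\*-algebra has generator rank one. In particular:*

1. *every $\mathcal Z$-stable C\*-algebra has real rank at most one;*
2. *in every separable $\mathcal Z$-stable C\*-algebra, unital or not, the generators form a dense $G_\delta$-set.*

Write $T(A)$ for the set of tracial states and $d_\tau(x)=\lim_n\tau(x^{1/n})$. A unital algebra $A$ with $T(A)\neq\emptyset$ has *strict comparison* if, for $x,y\in(A\otimes\mathcal K)_+$, the inequalities $d_\tau(x)<d_\tau(y)$ for all $\tau\in T(A)$ imply Cuntz subequivalence $x\precsim y$.

**Theorem B.** *Let $A$ be a simple, separable, unital, infinite-dimensional C\*-algebra with $T(A)\ne\emptyset$ and strict comparison. Then $\operatorname{gr}(A)=1$.*

For example, a generic element of $C_r^*(\mathbb F_n)$ is a generator, for $2\le n\le\infty$. These algebras have strict comparison by [AGKP] and [Rb, Proposition 6.3.2]. They are not $\mathcal Z$-stable and have no nontrivial projections.

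Theorem A uses only long-established results. Theorem B also uses recent preprints, notably the existence theorem of [ELN2]. These inputs are stated in Section 4.

### The idea

The classical method, used for instance in [TW, T3], stores information in matrix entries of one self-adjoint element and reads it with functions of the other. In a density problem both elements are prescribed up to a small error, and their spectra need not have gaps.

For Theorem A, we perturb $a\otimes1$ so that it acts with finite, pairwise disjoint spectra on nine right ideals of $A\otimes\mathcal Z$. These right ideals are invariant under $A\otimes1$, so on them we can read the matrix entries of a perturbation of $b\otimes1$. The top of the spectrum of the perturbed $b\otimes 1$ supplies a first element of these right ideals, from which we generate a whole two-sided ideal. We then pass to the quotient and repeat.

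## 2. Preliminaries

We write $\operatorname{her}(x)=\overline{xAx}$ for $x\ge 0$. We use the following standard fact [R1, Proposition 2.4].

**(C)** If $f$ is a positive contraction and $f\precsim y$, there is a contraction $v\in\overline{yA}$ with $v^*v=(2f-1)_+$. Note that $v^*vc=c$ whenever $fc=c$.

From [T1] (see also [T2, Section 2]) we use the following.

**(G)** The generator rank does not increase on passing to ideals or inductive limits. It dominates the real rank, and it is at least one for noncommutative algebras.

The Jiang–Su algebra $\mathcal Z$ is simple, nuclear, and has no nontrivial projections. It has a unique tracial state $\tau$ and strict comparison [JS, R2], and it is singly generated [TW]. We also need two further facts.

**(Z1)** Hereditary subalgebras of separable $\mathcal Z$-stable algebras are $\mathcal Z$-stable. If $A$ is separable and $\mathcal Z$-stable, there are isomorphisms $\theta_n\colon A\otimes\mathcal Z\to A$ with $\theta_n(a\otimes1)\to a$ for all $a\in A$ [ToW].

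**(Z2)** For each $n$ there are completely positive contractive order zero maps $\varphi\colon M_n\to\mathcal Z$ with $\tau(\varphi(1))$ arbitrarily close to $1$ [R2, Section 2]. With $h=\varphi(e_{11})$, one can identify $\operatorname{her}(\varphi(1))$ with $M_n\otimes\operatorname{her}(h)$ so that $\varphi(c)=c\otimes h$ [WZ].

If a unital algebra $D$ has no characters and $C^*(1,a,b)=D$, then $C^*(a,b)=D$, since $C^*(a,b)$ is an ideal of codimension at most one. We may therefore adjoin the unit in all generation arguments below.

**Lemma 2.1.** *If $C$ is separable, then $C\otimes\mathcal Z$ is generated by two elements.*

*Proof.* Let $h\in C$ be strictly positive and let $z$ generate $\mathcal Z$. Let $(c_n)$ be dense in the unit ball of $C_{\rm sa}$, and let $(e_n)$ be pairwise orthogonal nonzero positive contractions in $\mathcal Z$. Put $d=\sum_n2^{-n}c_n\otimes e_n$ and $G=C^*(h\otimes z,\ h\otimes1+id)$.

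Then $G$ contains $h^k\otimes W$ for every word $W$ in $z,z^*$ of length at most $k$. By the Stone–Weierstrass theorem, $G\supseteq C^*(h)\otimes\mathcal Z$. For $z_1,z_2\in\mathcal Z$, it follows that $G$ contains
$$\lim_m\,(h^{1/m}\otimes z_1e_n)\,d\,(h^{1/m}\otimes z_2)=2^{-n}c_n\otimes z_1e_n^2z_2 .$$
Since $\mathcal Z$ is simple, $G\supseteq c_n\otimes\mathcal Z$ for all $n$. ∎

The next lemma is our substitute for real rank zero. Let $\xi_1,\dots,\xi_{10}$ be the standard basis of $\mathbb C^{10}$.

**Lemma 2.2.** *For $\varepsilon>0$ there are pairwise disjoint closed sets $\Lambda_1,\dots,\Lambda_9\subseteq\mathbb R$ and a continuous map $Y\colon\mathbb R\to(M_{10})_{\rm sa}$ such that, for all $t$:*

1. *$\|Y(t)-t1\|\le\varepsilon$;*
2. *for $j\le9$, the vector $\xi_j$ is a sum of eigenvectors of $Y(t)$ with eigenvalues in $\Lambda_j$.*

*Proof.* After rescaling, we may take $\varepsilon=10$. Put $\Lambda_j=j+9\mathbb Z$. For an integer $\nu$, let $Y(\nu)$ be diagonal, with last entry $\nu+9$ and with $j$-th entry the unique element of $\Lambda_j\cap\{\nu,\dots,\nu+8\}$ for $j\le 9$.

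Let $i$ be the index with $\nu\in\Lambda_i$. On $[\nu,\nu+\frac12]$, conjugate $Y(\nu)$ by the rotation of the $(\xi_i,\xi_{10})$-plane through an angle increasing from $0$ to $\pi/2$. The two eigenvalues on this plane, $\nu$ and $\nu+9$, both lie in $\Lambda_i$, so (2) holds. At the end these two diagonal entries have been exchanged.

On $[\nu+\frac12,\nu+1]$, increase the last entry linearly from $\nu$ to $\nu+10$. This preserves (2) and ends at $Y(\nu+1)$. Throughout, the spectrum lies in $[\nu,\nu+10]$, which gives (1). ∎

## 3. $\mathcal Z$-stable algebras

**Theorem 3.1.** *Let $A$ be unital and separable, $a,b\in A_{\rm sa}$, and $\varepsilon>0$. Then $A\otimes\mathcal Z$ is generated by self-adjoint elements $a',b'$ with $\|a'-a\otimes1\|\le\varepsilon$ and $\|b'-b\otimes1\|\le2\varepsilon$.*

Put $D=A\otimes\mathcal Z$, and regard $A$ and $\mathcal Z$ as commuting subalgebras of $D$.

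### 3.1. Coordinates

By (Z2) and functional calculus, $\mathcal Z$ has a hereditary subalgebra $M_{10}\otimes Z_0$ with positive norm-one elements $h_0,h_1,h_2\in Z_0$ such that
$$h_0h_1=h_1,\qquad h_1h_2=h_2,\qquad \theta:=d_\tau(e_{11}\otimes h_2)>\tfrac1{11}.$$
For $c$ in $A\otimes Z_0$, or in $Z_0=1\otimes Z_0$, let $[c]_{ij}\in D$ be the matrix with $c$ in position $(i,j)$ and zeros elsewhere.

Let $C=A\otimes\overline{h_2Z_0h_2}$. Then $M_{10}(C)$ is hereditary in $D$, and $h_0,h_1$ act as units on $C$. By (Z1) and Lemma 2.1, $C$ is generated by two elements $g_1,g_2$.

Put $u_{ij}=[h_0]_{ij}$, and consider the closed right ideals
$$R_j=\{d\in D:u_{jj}d=d\},\qquad S_j=\overline{[h_2]_{jj}D}\subseteq R_j.$$
Both are invariant under left multiplication by $A$. For $d\in R_j$ we have
$$u_{ij}d\in R_i,\qquad u_{li}u_{ij}d=u_{lj}d,\qquad u_{il}d=0\quad(l\ne j).\tag{3.1}$$
Moreover, $u_{ij}S_j\subseteq S_i$ and $[C]_{ij}\subseteq S_i$.

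Let $k=\sum_{i\le8}[h_1]_{ii}\in\mathcal Z$ and $q=\sum_{i=6}^8[h_2]_{ii}\in\mathcal Z$. Since $1-k$ is orthogonal to $\sum_{i\le8}[h_2]_{ii}$,
$$d_\tau(1-k)\le1-8\theta<3\theta=d_\tau(q).$$
By strict comparison and (C), there is
$$w\in\overline{q\mathcal Z}\quad\text{with}\quad w^*w=(1-2k)_+.$$
For $i\le5$, the element $k$ acts as the identity on $S_i$ and $q$ annihilates $S_i$. Hence
$$wS_i=w^*S_i=0\qquad(i\le5).\tag{3.2}$$

### 3.2. The perturbations

With $Y$ from Lemma 2.2, define
$$a'=a+\sum_{i,j=1}^{10}\big(Y_{ij}(a)-\delta_{ij}a\big)u_{ij}.$$
The sum is $(Y(a)-a\otimes1_{10})\otimes h_0$, so $a'$ is self-adjoint and $\|a'-a\|\le\varepsilon$.

For $d\in R_j$, (3.1) gives $a'd=\sum_iY_{ij}(a)u_{ij}d$. By induction and polynomial approximation,
$$f(a')d=\sum_if(Y)_{ij}(a)\,u_{ij}d$$
for every continuous $f$. Choose $f_l$ equal to $1$ on $\Lambda_l$ and to $0$ on the other $\Lambda_j$, and put $P_l=f_l(a')$. Lemma 2.2(2) gives
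$$P_ld=\delta_{lj}\,d\qquad(d\in R_j,\ \ j,l\le9).\tag{3.3}$$

Next define
$$
\begin{aligned}
x&=\tfrac12\big([h_2]_{11}-[h_2]_{12}-[h_2]_{21}+[h_2]_{22}\big),\\
J&=\sum_{i,j\le9}u_{ij},\qquad y=J+w+w^*,\\
s&=[g_1]_{43}+[g_1^*]_{34}+[g_2]_{53}+[g_2^*]_{35}.
\end{aligned}
$$
The elements $x,J,y$ lie in $\mathcal Z$, and $x$ is positive of norm one. The columns of $x$ sum to zero, so $Jx=0$. Together with (3.2), this gives
$$(y+s)x=0=x(y+s).\tag{3.4}$$
Fix $\delta>0$ with $\delta\|y+s\|\le\varepsilon/2$, and put
$$b'=b+\varepsilon x+\delta(y+s),\qquad B=C^*(1,a',b').$$
Then $\|b'-b\|\le2\varepsilon$. We must show that $B=D$.

### 3.3. Generating one ideal

**Proposition 3.2.** *If $t\in\mathbb R$ and $b\le t$, then $B$ contains the ideal of $D$ generated by $(b-t+\varepsilon/2)_+$.*

*Proof.* Write $B_i=B\cap S_i$.

**Step 1: an element of $B_1$.** Since $x$ commutes with $b$, (3.4) implies that every word in $b$, $x$, $y+s$ containing both $x$ and $y+s$ is zero. Hence
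$$f(b')=f(b+\varepsilon x)+f\big(b+\delta(y+s)\big)-f(b)$$
for polynomials $f$, and so for all continuous $f$. For $f(\lambda)=(\lambda-t-\varepsilon/2)_+$, the last two terms vanish. Thus
$$m:=(b+\varepsilon x-t-\varepsilon/2)_+\in B.$$
In the commutative algebra $C^*(1,b,x)$, the element $m$ vanishes wherever $x$ does. Therefore $m\in\overline{xD}$.

We have $u_{11}x\in S_1$ and $x=u_{11}x-u_{21}u_{11}x$. So $m_1:=u_{11}m$ lies in $S_1$, and
$$m=m_1-u_{21}m_1.\tag{3.5}$$
By (3.3), $m_1=P_1m\in B_1$.

**Step 2: reading matrix entries.** Let $i\le5$ and $l\le9$, with $l\ne i$ and $\{i,l\}\ne\{1,2\}$. Let $s_{li}$ be the summand of $s$ in position $(l,i)$, or zero if there is none. For $d\in S_i$, we claim that
$$P_l\,b'd=\delta(u_{li}+s_{li})d.\tag{3.6}$$
Indeed, $bd\in R_i$, so $P_lbd=0$. If $i\ge3$, then $xd=0$. If $i\le2$, then $xd\in R_1+R_2$ and $l\ge3$. In both cases $P_lxd=0$. By (3.2), $wd=w^*d=0$. Finally, (3.3) gives $P_lJd=u_{li}d$ and $P_lsd=s_{li}d$. This proves (3.6).

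Applying (3.6) where $s_{li}=0$, we obtain
$$u_{l1}B_1\subseteq B_l\quad(3\le l\le9),\qquad u_{li}B_i\subseteq B_l\quad(l\le2,\ 3\le i\le5).$$
Composing these inclusions gives $u_{l1}B_1\subseteq B_l$ for all $l\le9$, and $u_{li}B_i\subseteq B_l$ for all $i,l\in\{3,4,5\}$. By subtraction, (3.6) now gives $s_{li}B_i\subseteq B_l$ for $i,l\in\{3,4,5\}$.

Hence $B_1$ is invariant under left multiplication by $u_{14}[g_1]_{43}u_{31}=[g_1]_{11}$. Likewise it is invariant under $[g_1^*]_{11}$, $[g_2]_{11}$ and $[g_2^*]_{11}$, and therefore under all of $[C]_{11}$. Consequently
$$[C]_{l1}\,m_1\subseteq B\qquad(l\le9).$$

Let $V=\overline{Dm_1}$, a closed left ideal of $D$. We have $m_1=\lim_n[h_2^{1/n}]_{11}m_1$. Also $[h_2]_{ll}\,D\,[h_2^{1/n}]_{11}\subseteq[C]_{l1}$, because $M_{10}(C)$ is hereditary. It follows that
$$S_lV\subseteq B\qquad(l\le9).\tag{3.7}$$

**Step 3: $V\subseteq B$.** The set
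$$L=\{z\in\mathcal Z:zV\subseteq B\}$$
is a closed right ideal of $\mathcal Z$. The elements $x$, $w$, $Jw$ and $s$ lie in $S_1+\dots+S_9$. By (3.7), $x,w,Jw\in L$ and $sV\subseteq B$.

For $z\in L$ and $v\in V$, using that $b$ commutes with $z$,
$$\delta\,yzv=b'(zv)-z(bv)-\varepsilon x(zv)-\delta s(zv)\in B.$$
Thus $yL\subseteq L$. In particular, $w^*w=yw-Jw-w^2\in L$, and hence $w^*\in L$. Since $J=y-w-w^*$, we get $JL\subseteq L$.

As $k[h_1]_{99}=0$, we have $[h_1]_{99}=w^*w[h_1]_{99}\in L$. Therefore
$$\sum_{l\le9}[h_1]_{l9}=J[h_1]_{99}\in L.$$
For $v\in V$ we have $[h_1]_{l9}v\in R_l$. Applying $P_l$ to the element $\sum_{j\le9}[h_1]_{j9}v\in B$ shows that $[h_1]_{l9}\in L$. Hence $[h_1^2]_{ll}\in L$, and so $[h_1]_{ll}\in L$, for all $l\le9$.

Thus $L$ contains $2k+w^*w=2k+(1-2k)_+\ge1$. So $L=\mathcal Z$ and $V\subseteq B$.

**Step 4: the ideal.** The algebra $B$ contains the closed span of $VV^*$, which is the ideal generated by $m_1$. By (3.5), this ideal contains $m$. Since $\mathcal Z$ is simple and nuclear, the ideal has the form $I\otimes\mathcal Z$, with quotient $(A/I)\otimes\mathcal Z$.

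If $I=A$, we are done. Otherwise let $\bar b$ be the image of $b$ in $A/I$. Since $m$ vanishes in the quotient,
$$\max\operatorname{sp}(\bar b)+\varepsilon=\max\operatorname{sp}(\bar b\otimes1+\varepsilon\,1\otimes x)\le t+\varepsilon/2.$$
Hence $(b-t+\varepsilon/2)_+\in I$. ∎

### 3.4. Conclusion

*Proof of Theorem 3.1.* Let $I_t$ be the ideal of $A$ generated by $(b-t)_+$. The image of $b$ in $A/I_t$ is at most $t$.

The images of $a',b'$ in $(A/I_t)\otimes\mathcal Z$ are given by the same formulas, applied to the images of $a,b,g_1,g_2$. The images of $g_1,g_2$ generate $(A/I_t)\otimes\overline{h_2Z_0h_2}$, and the bound on $\delta$ still holds. So Proposition 3.2 applies in this quotient and gives
$$I_{t-\varepsilon/2}\otimes\mathcal Z\subseteq B+I_t\otimes\mathcal Z\qquad(t\in\mathbb R).$$
We have $I_t=0$ for $t=\|b\|$ and $I_t=A$ for $t<-\|b\|$. After finitely many steps we obtain $B=D$. ∎

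*Proof of Theorem A.* If $A$ is unital, separable and $\mathcal Z$-stable, then Theorem 3.1 and (Z1) show that generating self-adjoint pairs are dense. Thus $\operatorname{gr}(A)\le1$.

A general $\mathcal Z$-stable algebra $A\cong A\otimes\mathcal Z$ is an ideal in $\widetilde A\otimes\mathcal Z$. The latter is the inductive limit of the algebras $A_0\otimes\mathcal Z$, where $A_0$ ranges over the unital separable subalgebras of $\widetilde A$. By (G), $\operatorname{gr}(A)\le1$, with equality if $A\ne0$. Statements (1) and (2) follow from the properties of the generator rank recalled in the introduction. ∎

## 4. Simple algebras with strict comparison

Throughout this section, $A$ is as in Theorem B. Recall that a C\*-algebra is *pure* if its Cuntz semigroup is almost unperforated and almost divisible. We use three external inputs.

**(S1)** All lower semicontinuous 2-quasitraces on $A$ are traces [NR, Theorem 3.6]. The algebra $A$ is pure [T4, Corollary B], has stable rank one [L, Corollary 1.3], and contains $\mathcal Z$ unitally [APT, Proposition 7.6.5]. See [ELN2, Sections 1–2] for this combination. We fix a unital copy $\mathcal Z\subseteq A$.

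**(S2)** A separable unital C\*-algebra, not necessarily simple, that has a tracial state, has strict comparison, and contains $\mathcal Z$ unitally is singly generated [ELN2, Theorem 1.2].

**(S3)** An extension of pure C\*-algebras is pure [PTV, Theorem 4.11].

We will perturb a given pair so that it generates a small hereditary subalgebra $\operatorname{her}(e)$, and so that $e$ is full in the algebra generated by the pair.

### 4.1. Generators for small hereditary subalgebras

A bound of the following kind appears within the proof in [ELN2]. We derive the form we need from (S2).

**Lemma 4.1.** *If $e\in\mathcal Z_+$ is nonzero and noninvertible, then $E=\overline{eAe}$ is generated by ten positive elements.*

*Proof.* The spectrum of $e$ is an interval, so $E$ is nonunital. By (Z1), $\mathcal Z$ embeds unitally in $M(\overline{e\mathcal Ze})\subseteq M(E)$. Let $C\subseteq M(E)$ be the sum of $E$ and this copy of $\mathcal Z$. Then $C/E\cong\mathcal Z$. Since $E$ is simple and essential, the only ideals of $C$ are $0$, $E$ and $C$.

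As $E\otimes\mathcal K\cong A\otimes\mathcal K$, the algebra $E$ is pure and its bounded 2-quasitraces are traces. By (S3), $C$ is pure.

*Every bounded 2-quasitrace $q$ on $C$ is a trace.* It induces a 2-quasitrace $q_\omega$ on the norm ultrapower $C_\omega$ (see [BH]). A quasicentral approximate unit $(u_n)$ of $E$ defines $u\in C_\omega\cap C'$ with $(1-u)E=0$. For $c\in C_+$,
$$q(c)=q_\omega(uc)+q_\omega((1-u)c).$$
The first term equals $\lim_\omega q(u_n^{1/2}cu_n^{1/2})$, which is additive in $c$ because $q|_E$ is a trace. The second term defines a 2-quasitrace on $C/E\cong\mathcal Z$, and is additive by [H].

*The algebra $C$ has strict comparison.* Suppose that $d_\sigma(x)<d_\sigma(y)$ for all $\sigma\in T(C)$. Using the trace of $C/E$, we see that $y\notin E\otimes\mathcal K$, so $y$ is full.

Given $\eta>0$, there is a continuous function on $T(C)$ lying between $d_\sigma((x-\eta)_+)$ and $d_\sigma(x)$. By compactness and lower semicontinuity, there is $0<\gamma<1$ with $d_\sigma((x-\eta)_+)\le\gamma d_\sigma(y)$ on $T(C)$. This inequality holds for all lower semicontinuous 2-quasitraces: the bounded ones are traces, and the unbounded ones assign infinite rank to the full element $y$. Almost unperforation gives $(x-\eta)_+\precsim y$ [ERS, Proposition 6.2]. Hence $x\precsim y$.

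By (S2), $C$ has a generator $g$. Let $G=C^*(e,ge,g^*e)\subseteq E$. Since $G=\overline{eG}$, both $g$ and $g^*$ multiply $G$ into itself. So $G$ is an ideal of $C$ containing $e$, and $G=E$. Thus $E$ has five self-adjoint generators. Take their positive and negative parts. ∎

### 4.2. Finding room

Call $x\in A$ *$\kappa$-small* if $d_\tau(x^*x)<\kappa$ for all $\tau\in T(A)$.

**Lemma 4.2.** *For each nonzero $y\in A_+$ there is $\kappa\in(0,1)$ with the following property. If $f$ is a $\kappa$-small positive contraction, $x\in A$ is $\kappa$-small, and $\eta>0$, then there is $v\in\overline{yA}$ with*
$$v^*v=(2f-1)_+,\qquad\|v^*x\|\le\eta.$$

*Proof.* Assume $\|y\|=1$, and put $2\kappa=\min_\tau\tau((y^2-\frac12)_+)$. This is positive because $A$ is simple. Let
$$c=yxx^*y,\qquad g(t)=(1-t/\eta^2)_+,\qquad p=y\,g(c)\,y.$$
The positive element $y^2-p=y(1-g(c))y$ is Cuntz below $xx^*$, so it is $\kappa$-small. Since $y^2$ is within $\frac12$ of $(p-\frac12)_++(y^2-p)$, we have
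$$(y^2-\tfrac12)_+\precsim(p-\tfrac12)_+\oplus(y^2-p).$$
Hence $d_\tau((p-\frac12)_+)>\kappa$ for all $\tau$. Strict comparison and (C) give $v\in\overline{(p-\frac12)_+A}\subseteq\overline{yA}$ with $v^*v=(2f-1)_+$.

Since $\min(2p,1)\,v=v$ and $\|v\|\le1$,
$$\|v^*x\|^2\le2\|x^*px\|=2\|g(c)c\|\le\eta^2.\qquad∎$$

### 4.3. Cyclic elements

The next lemma is a form of the block Lanczos reduction from linear algebra.

**Lemma 4.3.** *Let $Q$ be unital of stable rank one, and let $1=p_1+\dots+p_n$ with equivalent projections $p_i$. Every $b\in Q_{\rm sa}$ can be approximated by $c\in Q_{\rm sa}$ such that, in every unital representation, $p_1$ annihilates no nonzero eigenvector of $c$.*

*Proof.* We use induction on $n$. The case $n=1$ is trivial. Stable rank one passes to corners and implies cancellation of projections.

Let $v^*v=p_1$ and $vv^*=p_2$. After a small self-adjoint perturbation of $b$, the element $v^*bp_1$ is invertible in $p_1Qp_1$. Put $x=(1-p_1)bp_1$. Then $x^*x$ is invertible in $p_1Qp_1$, so $x$ has a range projection $q\in Q$ with $p_1\sim q\le1-p_1$.

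By cancellation, $1-p_1$ is a sum of $n-1$ equivalent projections, the first of which is $q$. Apply the induction hypothesis to $(1-p_1)b(1-p_1)$, obtaining $c'$. Let $c$ be $b$ with this corner replaced by $c'$.

Suppose that $c\xi=\lambda\xi$ and $p_1\xi=0$. Then $x^*\xi=p_1c\xi=0$, so $q\xi=0$. Also $c'\xi=\lambda\xi$. Hence $\xi=0$. ∎

Let $\mu_{\tau,b}$ denote the spectral measure of $b\in A_{\rm sa}$ with respect to $\tau$.

**Lemma 4.4.** *Let $\kappa>0$. For a dense set of $b\in A_{\rm sa}$ there is $\delta>0$ such that $\mu_{\tau,b}([\lambda-\delta,\lambda+\delta])<\kappa$ for all $\tau\in T(A)$ and $\lambda\in\mathbb R$.*

*Proof.* Let $Q$ be the quotient of $\ell^\infty(A)$ by the ideal of sequences $(x_j)$ with $\sup_\tau\tau(x_j^*x_j)\to0$. Stable rank one passes to products and quotients, so $Q$ has stable rank one.

Fix $n>1/\kappa$. The maps in (Z2) induce a unital order zero map $M_n\to Q$, which is therefore a \*-homomorphism. Given $b$ and $\varepsilon>0$, choose $c\in Q_{\rm sa}$ as in Lemma 4.3, with $p_1=e_{11}$ and $\|c-b\|<\varepsilon$.

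Let $\sigma\in T(Q)$. Each eigenprojection $q$ of $c$ in $\pi_\sigma(Q)''$ satisfies $q\wedge(1-p_1)=0$, so $q\precsim p_1$. Thus all atoms of $\mu_{\sigma,c}$ have mass at most $1/n$.

Lift $c$ to a self-adjoint sequence $(c_j)$ with $\|c_j-b\|<\varepsilon$. Suppose no $c_j$ has the required property. Then there are $\tau_j$ and $\lambda_j$ with
$$\mu_{\tau_j,c_j}([\lambda_j-1/j,\lambda_j+1/j])\ge\kappa.$$
Along a free ultrafilter $\omega$, put $\sigma((x_j))=\lim_\omega\tau_j(x_j)$ and $\lambda=\lim_\omega\lambda_j$. Then $\sigma(g(c))\ge\kappa$ for every continuous $g\ge0$ equal to $1$ near $\lambda$. So $\mu_{\sigma,c}(\{\lambda\})\ge\kappa>1/n$, a contradiction. ∎

Call $e\in A_+$ *cyclic* for $b\in A_{\rm sa}$ if $\sum_{j=0}^Nb^je^2b^j$ is invertible for some $N$.

**Proposition 4.5.** *For every nonzero $e\in A_+$, the set of $b\in A_{\rm sa}$ for which $e$ is cyclic is open and dense.*

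*Proof.* Openness is clear. For density we use an analogue of the Hautus test from control theory:

$(*)$ *If $(b-\lambda)^2+e^2$ is invertible for all $\lambda\in\mathbb R$, then $e$ is cyclic for $b$.*

Indeed, if $e$ is not cyclic, the elements $eb^j$, $j\ge0$, generate a proper closed left ideal. So in some unital representation there is a unit vector $\xi$ with $eb^j\xi=0$ for all $j$. The $b$-invariant subspace generated by $\xi$ is annihilated by $e$. It contains approximate eigenvectors of $b$ for some $\lambda$, so $(b-\lambda)^2+e^2$ is not invertible. This proves $(*)$.

Let $\kappa$ be given by Lemma 4.2 for $y=e$. For a $\kappa$-small positive contraction $f$, consider the open set
$$U_f=\{u\in U(A):1-f+u^*e^2u\text{ is invertible}\}.$$
We claim that $U_f$ is dense in the unitary group $U(A)$. Since $u\in U_{u_0fu_0^*}$ implies $uu_0\in U_f$, it suffices to show that $1\in\overline{U_f}$ for every such $f$.

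Let $0<\theta<\frac14$. Choose $v\in\overline{eA}$ with $v^*v=(2f-1)_+$ and $\|v^*f\|\le\theta/4$. Put $u=\exp(\theta(v-v^*))$, so that
$$\|u-1-\theta(v-v^*)\|\le2\theta^2.$$
If $u\notin U_f$, some representation contains a unit vector $\xi$ with $f\xi=\xi$ and $eu\xi=0$. Then $v^*u\xi=0$, $v^*v\xi=\xi$ and $\|v^*\xi\|\le\theta/4$. This gives the contradiction
$$0=\|v^*u\xi\|\ge\theta-\theta/4-\theta^2/4-2\theta^2>0.$$
So $u\in U_f$. Letting $\theta\to0$ proves the claim.

Now let $b$ have the property in Lemma 4.4. Then there are finitely many continuous functions $f_i\colon\mathbb R\to[0,1]$ such that each $f_i(b)$ is $\kappa$-small and the sets $\{f_i=1\}$ cover $\operatorname{sp}(b)$. By the claim, there are unitaries $u\in\bigcap_iU_{f_i(b)}$ arbitrarily close to $1$.

For such $u$, no unit vector in any unital representation satisfies $b\xi=\lambda\xi$ and $eu\xi=0$, because then $f_i(b)\xi=\xi$ for some $i$. Thus $(b-\lambda)^2+u^*e^2u$ is invertible for all $\lambda$. By $(*)$, $e$ is cyclic for $ubu^*$. ∎

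### 4.4. Proof of Theorem B

Let $a,b\in A_{\rm sa}$ and $\varepsilon>0$. We may assume that $a$ is not a scalar. After truncating $a$ slightly at both ends of its spectrum, we may further assume that there are $\alpha<\beta$ and nonzero $y_-,y_+\in A_+$ with
$$\alpha\le a\le\beta,\qquad ay_-=\alpha y_-,\qquad ay_+=\beta y_+.$$
In particular $y_-y_+=0$. Let $\kappa$ satisfy Lemma 4.2 for both $y_-$ and $y_+$.

**Step 1: small elements of $\mathcal Z$.** Using (Z2) and functional calculus, choose positive norm-one elements $r_0,r_1\in\mathcal Z$ such that $r_1r_0=r_0$ and $r_1$ is $\kappa$-small. Then $\operatorname{sp}(r_0)=[0,1]$.

Choose nonzero $f_1,\dots,f_{10}\in C_0((0,1])_+$ with disjoint supports. Then choose positive norm-one elements $e_0,e_1\in\mathcal Z$ with $e_1e_0=e_0$ and
$$d_\tau(e_1)<\min_id_\tau(f_i(r_0))<\kappa.$$
These ranks do not depend on $\tau\in T(A)$.

**Step 2: a subalgebra at the top of the spectrum of $a$.** By Lemma 4.2 with $x=0$, there is $v\in\overline{y_+A}$ with $v^*v=(2e_1-1)_+$. Put $e=ve_0v^*$ and $\hat e=vv^*$. Then $\hat ee=e$, and $d_\tau(\hat e)\le d_\tau(e_1)$.

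Conjugation by $v$ is an isomorphism from $\overline{e_0Ae_0}$ onto $E=\overline{eAe}$. By Lemma 4.1, $E$ has positive generators $c_1,\dots,c_{10}$.

By Proposition 4.5, after an arbitrarily small perturbation of $b$, the element $e$ is cyclic for $b$. Choose $0<\eta<\varepsilon/4$ such that $e$ is cyclic for every self-adjoint element within $4\eta$ of $b$.

**Step 3: room at the bottom of the spectrum of $a$.** The element $b\hat e$ is $\kappa$-small. By Lemma 4.2, there is $w\in\overline{y_-A}$ with $w^*w=(2r_1-1)_+$ and $\|w^*b\hat e\|\le\eta$. Put $r=wr_0w^*$ and $\hat r=ww^*$. Then
$$\hat rr=r,\qquad\hat r\hat e=0,\qquad\|\hat rb\hat e\|\le\eta.$$
Since $f_i(r)=wf_i(r_0)w^*$ has the same rank as $f_i(r_0)$, we have $d_\tau(\hat e)<d_\tau(f_i(r))$ for all $\tau$. By strict comparison and (C), there are $v_i\in\overline{f_i(r)A}$ such that $v_i^*v_i$ acts as a unit on $E$.

**Step 4: the perturbation.** Let $z=\delta\sum_iv_ic_i^{1/2}$, where $\delta>0$ is so small that $\|z\|\le\eta$. Define
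$$a'=a+\varepsilon(e-r),\qquad b'=b+(z-\hat rb\hat e)+(z-\hat rb\hat e)^*.$$
Then $\|a'-a\|\le\varepsilon$ and $\|b'-b\|\le4\eta<\varepsilon$. Let $B=C^*(1,a',b')$.

Since $ae=\beta e$, $ar=\alpha r$ and $er=0$, we have $(a'-\beta)_+=\varepsilon e$ and $(\alpha-a')_+=\varepsilon r$. So $e,r\in B$. Furthermore,
$$f_i(r)^{1/n}\,b'\,e^{1/n}=f_i(r)^{1/n}\,z\,e^{1/n}\longrightarrow\delta\,v_ic_i^{1/2}.$$
Hence $B$ contains $(v_ic_i^{1/2})^*(v_ic_i^{1/2})=c_i$ for each $i$, and so $E\subseteq B$.

Finally, $e$ is cyclic for $b'$, so some $T=\sum_{j\le N}(b')^je^2(b')^j\in B$ is invertible. For every $c\in A$,
$$TcT=\sum_{j,l\le N}(b')^j\,\big(e^2(b')^jc\,(b')^le^2\big)\,(b')^l\in B,$$
because the bracketed terms lie in $E$. Since $T^{-1}\in B$, we get $B=A$.

Thus generating pairs are dense in $A_{\rm sa}^2$. As $A$ is noncommutative, $\operatorname{gr}(A)=1$. ∎
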